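\documentclass[10pt,twocolumn,twoside]{IEEEtran}

\usepackage[noadjust]{cite}
\usepackage[cmex10]{amsmath}
\usepackage{amsthm, amssymb, algorithm, algorithmic}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\F}{\mathbb{F}}

\title{Compaction in Linear Size and Logarithmic Depth Using Node-Split Ramanujan Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $n$ and $w$, we construct a Boolean circuit of size $\cO(nw)$ and depth $\cO(\log n+\log w)$ that sorts $n$ records, each with a one-bit key and a $w$-bit payload. Both bounds are optimal. Earlier circuits lose a factor that grows with $\log^* n-\log^* w$, and it was open whether this factor can be removed. We regard the records to be moved as erasures and peel them on a sequence of Tanner graphs that are related by node splitting, with the splits prescribed by Ramanujan graphs. Both the fraction of erasures left and the cost of peeling decay double exponentially along the sequence. As a consequence, records with $k$-bit keys can be sorted in size $\cO(nk(k+w))$, and simultaneously in depth $\cO(\log n+\log w)$ whenever $n>2^{4k+7}$.
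\end{abstract}

\section{Introduction}
The sorting network of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} orders $n$ records with $\cO(n\log n)$ comparators. If each record consists of a $k$-bit key and a $w$-bit payload, this gives a Boolean circuit of size $\cO((k+w)n\log n)$. A comparator network needs $\Omega(n\log n)$ comparators even for $k=1$~\cite{Knuth}, but a general circuit is not subject to this bound. The case $k=1$ is called \emph{(tight) compaction}: the records with key $0$ are to be moved in front of those with key $1$, in any order. Compaction is the basic step in circuits for selection and for sorting short keys~\cite{ALS}, and in optimal oblivious RAM~\cite{OptORAMa}.

A superconcentrator can move the payloads with $\cO(nw)$ gates once its switches are set. The difficulty lies in computing the settings. Pippenger~\cite{Pippenger} gave a routing procedure that takes $\cO(\log n)$ rounds, in which the number of unrouted records falls geometrically. A sequential machine therefore does linear work. A circuit does not know in advance where the unrouted records will be, and a direct implementation spends $\Theta(n)$ gates on every round.

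Asharov, Lin and Shi~\cite{ALS} reduced the size of compaction circuits to
\[
\cO(nw)\cdot\max\{1,(\log^* n-\log^* w)^{2+\epsilon}\}
\]
for every $\epsilon>0$, and also gave the bound $\cO(2^wn)$. Kouck\'y and Kr\'al~\cite{KK} obtained size $\cO(nw(1+\log^* n-\log^* w))$ and depth $\cO(\log^3 n)$. Lin and Shi~\cite{LS} obtained the optimal depth, with a size overhead polynomial in $\log^* n-\log^* w$. These bounds are linear when $w$ is constant or at least a fixed iterated logarithm of $n$, but not in between. For $w=\log^* n$, the best of them is $\cO(nw\log^* n)$. In recent work, Condon, et al.~\cite[Sec.~6]{Condon} record as open the question of whether the overhead can be removed for every $w$.

In this paper, we remove it. We show that compaction has circuits of size $\cO(nw)$ and depth $\cO(\log n+\log w)$, with absolute implied constants. We also remove the corresponding factor from the bounds of~\cite{ALS,LS} for sorting $k$-bit keys and for extracting the $r$ smallest records.

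Our construction has a parallel in coding for the wiretap channel. Subramanian, Thangaraj, Bloch and McLaughlin~\cite{STBM} split the nodes of the Ramanujan graphs of Lubotzky, Phillips and Sarnak (LPS)~\cite{LPS} to obtain Tanner graphs with prescribed degrees. On these graphs the fraction of unresolved erasures decays double exponentially, and it drops below $1/n$ after $\cO(\log\log n)$ iterations. We apply node splitting repeatedly, so that graphs of widely different degrees share the same variable nodes, and we regard unrouted records as erasures. As the erasures become rarer, we pass to larger nodes, which can describe them with fewer bits. The circuit handles the full array only at the start and at the end of this process. The analysis in~\cite{STBM} concerns random erasures and rests on girth. Our erasures are arbitrary, and we use the eigenvalues and the quaternion arithmetic of the LPS graphs instead.

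Section~\ref{sec:reduction} describes the circuit model and reduces all our results to a relaxed problem, loose compaction. Section~\ref{sec:peeling} analyzes peeling under repeated node splitting. Section~\ref{sec:graphs} constructs the graphs, explains how erasures are stored, and states the main theorems. Two longer proofs are in the appendices.

\section{Loose Compaction and Sorting}\label{sec:reduction}
Our circuits have fan-in and fan-out at most two. Bounding the fan-out changes the size by a constant factor, so we ignore this restriction when only size is at issue. We assume $k,w\geq1$ and take logarithms to base two.

A \emph{selector} outputs one of two records according to a control bit. A \emph{switching circuit} consists of selectors and of Boolean \emph{control gates}, which may read keys but not payloads. With $s$ selectors and $g$ control gates, its \emph{cost} is $s+g$ and its Boolean size is $\cO(s(k+w)+g)$.

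A \emph{$\delta$-loose compactor} is a switching circuit that receives $n$ records, at most $\delta n$ of which are marked. It copies the marked records to distinct slots in an array of $\lfloor n/2\rfloor$ slots, and it indicates which slots are filled. It also has a return path, which accepts new contents for the filled slots and writes each to the position from which that slot was filled. We say that \emph{linear loose compactors exist} if, for some fixed $\delta>0$, there are $\delta$-loose compactors of cost $\cO(n)$ for all $n$.

\begin{lemma}[adapted from \cite{Pippenger,ALS}]\label{lem:tight}
If linear loose compactors exist, then compaction has switching circuits of cost $\cO(n)$.
\end{lemma}
\begin{IEEEproof}
The number $z$ of zero keys can be computed in unary with $\cO(n)$ gates~\cite{MP}. Colour red the records with key $1$ in the first $z$ positions, and colour blue the records with key $0$ in the other positions. It remains to solve the \emph{swap problem}: given equally many red and blue records, exchange them in red-blue pairs and leave the other records in place.

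There is a graph on the $n$ positions with $\cO(n)$ edges in which any two disjoint sets of size greater than $\delta n/2$ are joined by an edge. Indeed, $\lceil5/\delta^2\rceil n$ independent uniform edges fail to have this property with probability at most $3^ne^{-5n/4}<1$. Visit the edges in a fixed order. If the ends of an edge are red and blue, exchange the two records and remove their colours. Afterwards no edge joins red to blue, so at most $\delta n$ records are coloured. Move these records and their colours to $\lfloor n/2\rfloor$ slots, solve the swap problem there with the empty slots uncoloured, and use the return path. The cost satisfies $c(n)\leq c(\lfloor n/2\rfloor)+\cO(n)$.
\end{IEEEproof}

The next corollary uses the two-parameter recursion of~\cite{ALS}.

\begin{corollary}\label{cor:sort}
Suppose that linear loose compactors exist. For any $r$, the $r$ records with the smallest $k$-bit keys can be moved to the front with $\cO(n)$ selectors and $\cO(nk)$ control gates. The records can be sorted with $\cO(nk)$ selectors and $\cO(nk^2)$ control gates.
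\end{corollary}
\begin{IEEEproof}
Find the $r^\mathrm{th}$ smallest key one bit at a time, starting from the most significant bit. For each record we maintain how its key compares with the prefix found so far. Each new bit then takes one count and $\cO(n)$ gates. Mark all records with a smaller key, and mark the required number of records with an equal key. For the latter, count the ties up a binary tree and divide the quota on the way down. A vertex at height $h$ uses $\cO(h+1)$ gates, for a total of $\cO(n)$. Lemma~\ref{lem:tight} now gives the first claim.

For sorting, we pad $n$ to a power of two, using an extra key bit to make the dummy records largest. Call the difference between the largest and smallest keys the \emph{spread}, and suppose that it is less than $2^h$. Apply the first claim with $r=n/2$. One of the two halves has spread less than $2^{h-1}$. Exchange the halves if necessary so that this one comes first, sort both recursively, and undo the exchange. The number of selectors satisfies
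\[
s(n,h)\leq s(n/2,h-1)+s(n/2,h)+Cn
\]
for a constant $C$, with $s(n,0)=s(1,h)=0$. Hence $s(n,h)\leq2Chn$. The control gates satisfy the same recursion with $Ck$ in place of $C$.
\end{IEEEproof}

For the depth, we rely on the following result.

\begin{theorem}[Lin and Shi \cite{LS}]\label{thm:LS}
If $n>2^{4k+7}$, then $n$ records can be sorted by a circuit of depth $\cO(\log n+\log w)$ and size
\[
\cO(nk(k+w))\cdot\max\{1,\log^* n-\log^*(k+w)\}^{\cO(1)}.
\]
\end{theorem}

The last factor is bounded when the records are long. We can make them long by sorting small blocks and then grouping records with equal keys.

\begin{lemma}\label{lem:depth}
Suppose that sorting has circuits of size $\cO(nk(k+w))$ for all $n,k,w$. Then, for $n>2^{4k+7}$, it has circuits of size $\cO(nk(k+w))$ and depth $\cO(\log n+\log w)$.
\end{lemma}
\begin{IEEEproof}
This is proved in Appendix~\ref{app:depth}.
\end{IEEEproof}

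Our task is therefore to build linear loose compactors, with no restriction on their depth.

\section{Asymptotic Behaviour of Peeling Under Node Splitting}\label{sec:peeling}
\subsection{Peeling - a Background}
Place the records on the edges of a $K$-regular bipartite expander and give each vertex $t$ slots, where $t$ is much smaller than $K$. A vertex with at most $t$ marked edges can store them all and remove their marks. If the marked set is sparse, repeating this rule removes every mark. This is peeling of erasures on an expander code~\cite{SS,Zemor}, and it performs loose compaction in $\cO(\log n)$ rounds.

In the Tanner graph of this code, a check node may be identified with the set of positions adjacent to it. \emph{Splitting} a node, as in~\cite[Algorithm~2]{STBM}, replaces this set by the parts of an equal partition. We will use a family of check nodes in which every node below the top level arises by splitting in two different ways.

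\subsection{Towers of Split Nodes}
Let $J\geq3$, and let the integers $K_1,\ldots,K_J$ satisfy
\begin{equation}\label{eqn:growth}
K_1\geq2^{100},\qquad K_j^{200}\leq K_{j+1}\leq K_j^{50000}.
\end{equation}
Put $N_0=1$, $N_j=K_1\cdots K_j$ and $t_j=\lceil K_j^{0.6}\rceil$. By induction,
\begin{equation}\label{eqn:small}
2^{j-1}\leq N_{j-1}\leq K_j^{0.01},\qquad 2^j\leq\log K_j.
\end{equation}

Consider a set of $N_J$ positions. A \emph{tower} assigns to each word $\kappa\in\{0,1\}^j$, $0\leq j<J$, a partition of the positions into sets of size $N_j$. These sets are the nodes of \emph{type} $\kappa$ and \emph{level} $j$. Nodes of different types are regarded as distinct, and the level-$0$ nodes are the positions themselves. For $1\leq j<J$ and $\kappa\in\{0,1\}^{j-1}$, we require the following.
\begin{enumerate}
\item Each node of type $\kappa0$ or $\kappa1$ splits into $K_j$ nodes of type $\kappa$, called its \emph{children}. Thus, a node of type $\kappa$ has two \emph{parents}.
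\item Let $G_\kappa$ be the bipartite multigraph with one edge for each node of type $\kappa$, joining its two parents. The second singular value of the biadjacency matrix of $G_\kappa$ is at most $2\sqrt{K_j}$.
\end{enumerate}

Let $S$ be the current set of marked positions. A node is \emph{occupied} if it meets $S$. A node of level $j\geq1$ is \emph{light} if at most $t_j$ of its children are occupied, and \emph{heavy} otherwise. The \emph{$\kappa$-path} of a position $x$ consists of the nodes containing $x$ whose types are the nonempty prefixes of $\kappa$. We call $x\in S$ \emph{$\kappa$-exposed} if every node on its $\kappa$-path is light. Algorithm~\ref{algo:peel} removes exposed positions. Since $S$ only shrinks, a light node stays light.

\begin{algorithm}
\caption{Peeling on a tower.}
\label{algo:peel}
\begin{algorithmic}[1]
\STATE Start with a set $S$ of at most $N_J/N_2$ positions. Perform \emph{phases} $j=1,\ldots,J-2$ in order.
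\STATE Phase $j$ consists of $\lceil\log K_{j+2}\rceil+1$ \emph{rounds}.
\STATE A round of phase $j$ consists of one \emph{step} for each $\kappa\in\{0,1\}^{j+1}$, in a fixed order.
\STATE The step of type $\kappa$ removes from $S$ all positions that are $\kappa$-exposed at the start of the step.
\end{algorithmic}
\end{algorithm}

\subsection{Double Exponential Decay of the Marked Set}
\begin{lemma}\label{lem:decay}
At the end of phase $j$, we have $|S|<N_J/N_{j+2}$. In particular, Algorithm~\ref{algo:peel} ends with $S=\emptyset$.
\end{lemma}
\begin{IEEEproof}
By induction on $j$, it is enough to show that a round of phase $j$ removes at least half of $S$ whenever $|S|\leq N_J/N_{j+1}$.

Call a node \emph{blocked} if both its parents are heavy at the start of the round. Fix $1\leq i\leq j+1$ and $\kappa\in\{0,1\}^{i-1}$. Each side of $G_\kappa$ has $N_J/N_i\geq|S|$ vertices, of which at most $|S|/t_i$ are heavy. By the expander mixing lemma~\cite{HLW}, the number of blocked nodes of type $\kappa$ is at most
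\[
\frac{K_i(|S|/t_i)^2}{N_J/N_i}+2\sqrt{K_i}\,\frac{|S|}{t_i}\leq3K_i^{-0.1}|S|.
\]
There are $2^{i-1}$ such types, and each such node has $N_{i-1}$ positions. By \eqref{eqn:growth} and \eqref{eqn:small}, the blocked nodes of levels $0,\ldots,j$ together contain at most
\[
\sum_{i=1}^{j+1}3K_i^{-0.08}|S|\leq|S|/2
\]
positions. From any other $x\in S$ we can move to a light parent $j+1$ times in succession. Hence $x$ is $\kappa$-exposed for some $\kappa\in\{0,1\}^{j+1}$, and it is removed no later than the step of that type.
\end{IEEEproof}

For a node $v$ of level at least one, let $D(v)$ be the set of positions $x$ such that $x$ is removed in a step of some type $\kappa$ and $v$ lies on the $\kappa$-path of $x$.

\begin{lemma}\label{lem:load}
For a node $v$ of level $i\geq1$, we have $|D(v)|\leq t_iN_{i-1}$. The sets $D(v)$ at level $1$ partition the initial set $S$.
\end{lemma}
\begin{IEEEproof}
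At the start of the first step that removes an element of $D(v)$, the node $v$ is light and all of $D(v)$ is still marked. Thus $D(v)$ is contained in at most $t_i$ children of $v$. The second claim follows from Lemma~\ref{lem:decay}, since each path has exactly one node of level $1$.
\end{IEEEproof}

The lists $D(v)$ at level $1$ therefore place the marked records in $t_1$ slots per node. It remains to compute these lists with $\cO(N_J)$ gates.

\section{Node-Split Ramanujan Graphs}\label{sec:graphs}
\subsection{The Graphs of Lubotzky, Phillips and Sarnak}
All quaternions below have integer coordinates. We write $\bar\beta$ for the conjugate of $\beta$ and call $\beta\bar\beta$ its norm. For a prime $q\equiv1\pmod4$, fix $\iota\in\F_q$ with $\iota^2=-1$. The map
\[
b_0+b_1\mathbf{i}+b_2\mathbf{j}+b_3\mathbf{k}\mapsto
\begin{pmatrix}b_0+\iota b_1&b_2+\iota b_3\\-b_2+\iota b_3&b_0-\iota b_1\end{pmatrix}
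\]
identifies the quaternions modulo $q$ with the $2\times2$ matrices over $\F_q$, and it takes the norm to the determinant. A quaternion of norm prime to $q$ thus permutes the set $\mathbb{P}^1(\F_q)$ of lines in $\F_q^2$. Its conjugate gives the inverse permutation, and scalars prime to $q$ act trivially.

For a prime $p\equiv1\pmod4$, let $\Lambda_p$ be the set of quaternions of norm $p$ with $b_0$ positive and odd and $b_1,b_2,b_3$ even. It has $p+1$ elements~\cite{LPS} and is closed under conjugation. We need the LPS theorem for a composite modulus.

\begin{theorem}[{\cite{LPS}, \cite[Thm.~7.4.3]{Lubotzky}}]\label{thm:LPS}
Let $p,q_1,\ldots,q_r$ be distinct primes congruent to $1$ modulo $4$, with each $q_i>p^8$. Let $\Gamma$ be the subgroup of $\prod_i\mathrm{PGL}_2(\F_{q_i})$ generated by $\Lambda_p$. The image of $\Gamma$ in the $i^\mathrm{th}$ factor contains $\mathrm{PSL}_2(\F_{q_i})$. Every eigenvalue $\mu$ of the Cayley graph of $\Gamma$ with generators $\Lambda_p$ satisfies $|\mu|=p+1$ or $|\mu|\leq2\sqrt p$.
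\end{theorem}

\begin{corollary}\label{cor:schreier}
With these hypotheses, let $\Gamma$ act coordinatewise on $X=\prod_i\mathbb{P}^1(\F_{q_i})$. The symmetric operator $(Tf)(y)=\sum_{\alpha\in\Lambda_p}f(\alpha y)$ has norm at most $2\sqrt p$ on the functions of mean zero on $X$.
\end{corollary}
\begin{IEEEproof}
The words of even length form a subgroup $\Gamma^+$ of index at most two in $\Gamma$, and they have square determinants. The image of $\Gamma^+$ in each factor is therefore the simple group $\mathrm{PSL}_2(\F_{q_i})$. These groups are pairwise non-isomorphic and each is a composition factor of $\Gamma^+$, so $\Gamma^+$ is their full product. In particular, it is transitive on $X$.

An eigenfunction of $T$ with eigenvalue $\pm(p+1)$ equals the average of its translates by words of length two. All these translates have the same Euclidean norm, so they all equal the function itself. It is thus $\Gamma^+$-invariant, and hence constant. Any other eigenfunction pulls back to an eigenfunction of the Cayley graph, to which Thm.~\ref{thm:LPS} applies.
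\end{IEEEproof}

\begin{lemma}\label{lem:kernel}
For each $a\in\mathbb{P}^1(\F_p)$ there is a unique $\alpha\in\Lambda_p$ whose kernel modulo $p$ is $a$. It can be computed from $a$ by a circuit of size $(\log p)^{\cO(1)}$.
\end{lemma}
\begin{IEEEproof}
A quaternion of norm $p$ is singular and nonzero modulo $p$, so it has rank one. Suppose that $\alpha,\alpha'$ have norm $p$ and the same kernel. Since $\alpha\bar\alpha=p$, the image of $\bar\alpha$ lies in this kernel. Hence $\alpha'\bar\alpha=pu$ for a quaternion $u$ of norm one, and $\alpha'=u\alpha$. If both lie in $\Lambda_p$, the parity and sign conditions force $u=1$. The first claim follows because $|\Lambda_p|=p+1$.

The quaternions that annihilate $a$ form a four-dimensional lattice given by two linear congruences. Their norms are multiples of $p$, so the shortest nonzero vectors are the eight unit multiples of $\alpha$. A shortest vector can be found in polynomial time in fixed dimension~\cite{Kannan}.
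\end{IEEEproof}

\subsection{Proposed Construction of Towers}
Algorithm~\ref{algo:tower} uses a different prime for each level of splitting. LPS generators for several primes were combined earlier in the cubical complexes of Jordan and Livn\'e~\cite{JL}, and in the lossless expanders of Hsieh, et al.~\cite{Hsieh}. We write $x_{>j}$ for $(x_{j+1},\ldots,x_J)$.

\begin{algorithm}
\caption{Constructing a tower from LPS generators.}
\label{algo:tower}
\begin{algorithmic}[1]
\STATE Take primes $p_j\equiv1\pmod4$ such that the numbers $K_j=p_j+1$ satisfy \eqref{eqn:growth}. Put $A_j=\mathbb{P}^1(\F_{p_j})$ and $X_j=A_{j+1}\times\cdots\times A_J$. The set of positions is $X_0$.
\STATE For $a\in A_j$, let $\alpha_j(a)$ be the element of $\Lambda_{p_j}$ with kernel $a$.
\STATE For a position $x$, put $\gamma_\emptyset(x)=1$. For $1\leq j<J$ and $\kappa\in\{0,1\}^{j-1}$, put
\[
\gamma_{\kappa0}(x)=\gamma_\kappa(x),\quad
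\gamma_{\kappa1}(x)=\alpha_j\big(\gamma_\kappa(x)x_j\big)\,\gamma_\kappa(x).
\]
\STATE The nodes of type $\kappa\in\{0,1\}^j$ are the sets
\[
[\kappa;y]=\{x:\gamma_\kappa(x)\,x_{>j}=y\},\qquad y\in X_j.
\]
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:tower}
Algorithm~\ref{algo:tower} produces a tower. Each prefix $(x_1,\ldots,x_j)$ occurs exactly once in each node of level $j$.
\end{lemma}
\begin{IEEEproof}
For $\kappa\in\{0,1\}^j$, the quaternion $\gamma_\kappa(x)$ depends only on $x_1,\ldots,x_j$ and has norm $\prod_{i\leq j}p_i^{\kappa_i}$. It therefore permutes $X_j$. This shows that the recursion is well defined and proves the second claim.

Now let $\kappa\in\{0,1\}^{j-1}$, $a\in A_j$ and $y\in X_j$. The definitions give
\[
[\kappa;(a,y)]\subseteq[\kappa0;y]\cap[\kappa1;\alpha_j(a)y].
\]
Thus each node of type $\kappa0$ or $\kappa1$ has exactly one child for each $a\in A_j$. The biadjacency matrix of $G_\kappa$ is the operator of Corollary~\ref{cor:schreier} for $p=p_j$ and $X=X_j$.
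\end{IEEEproof}

We call $a$ the \emph{label} of the child $[\kappa;(a,y)]$. A position $x$ in a node of type $\kappa\in\{0,1\}^j$ now has two descriptions of length $\cO(\log K_j)$. Its \emph{name} is $(x_1,\ldots,x_j)$. Its \emph{address} is the sequence of labels $(a_1,\ldots,a_j)$ met on the way up to the node, where
\[
a_i=\gamma_{\kappa_1\cdots\kappa_{i-1}}(x)\,x_i.
\]
By Lemma~\ref{lem:kernel}, we can convert either description to the other, one coordinate at a time, and compute $\gamma_\kappa(x)$ with $(\log K_j)^{\cO(1)}$ gates.

When a node removes a position, it must inform nodes of other types. The next lemma shows that there are few possible recipients. It is a form of the metacommutation of quaternion primes~\cite{CK}.

\begin{lemma}\label{lem:local}
Let $1\leq j\leq J-2$, and let $\kappa,\kappa'\in\{0,1\}^{j+1}$ end in the same symbol $s$. For every position $x$,
\begin{equation}\label{eqn:beta}
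\beta(x)=p_{j+1}^{-s}\,\gamma_{\kappa'}(x)\,\overline{\gamma_\kappa(x)}
\end{equation}
is a nonzero integer quaternion of norm at most $N_j^2$. If $x\in[\kappa;y]$, then $x\in[\kappa';\beta(x)y]$.
\end{lemma}
\begin{IEEEproof}
Integrality is clear for $s=0$. Let $s=1$. Modulo $p_{j+1}$, both $\gamma_\kappa(x)$ and $\gamma_{\kappa'}(x)$ have kernel $x_{j+1}$ by construction. The image of $\overline{\gamma_\kappa(x)}$ lies in this kernel, because $p_{j+1}$ divides the norm of $\gamma_\kappa(x)$. Hence $p_{j+1}$ divides $\gamma_{\kappa'}(x)\overline{\gamma_\kappa(x)}$.

In both cases, the norm of $\beta(x)$ is $\prod_{i\leq j}p_i^{\kappa_i+\kappa_i'}\leq N_j^2$. On $X_{j+1}$ it acts as $\gamma_{\kappa'}(x)\gamma_\kappa(x)^{-1}$, which gives the last claim.
\end{IEEEproof}

A node of type $\kappa$ thus meets at most $(2N_j+1)^4$ nodes of type $\kappa'$. This is a small power of its size $N_{j+1}$, so it can afford to send a list of removed positions to all of them.

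\subsection{Storing the Marked Set}
We store $S$ by means of layered sparse sums, as in Spielman's cascade~\cite{Spielman} and in counter braids~\cite{Braids}. Each layer is read by the elimination rule of an invertible Bloom table~\cite{GM}. Let $m_j=20\lceil K_j^{0.8}\rceil$, $M_0=1$ and $M_j=m_1\cdots m_j$. Since $m_i\leq K_i$ for all $i$,
\begin{equation}\label{eqn:shrink}
M_j/N_j\leq40K_j^{-0.2}.
\end{equation}
We say that a column of a $0$-$1$ matrix \emph{meets} the rows in which it has a one.

\begin{lemma}\label{lem:matrix}
There is an $m_j\times K_j$ $0$-$1$ matrix with $20$ ones per column in which any $s$ columns, $1\leq s\leq2t_j$, meet more than $10s$ rows.
\end{lemma}
\begin{IEEEproof}
Divide the rows into $20$ equal bands, and let each column choose one uniform row in each band, independently. Reveal the $20s$ choices of $s$ given columns in order. Given the earlier choices, each one repeats a row with probability at most $4K_j^{-0.2}$. Failure requires $10s$ repeats. The total failure probability is therefore at most
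\[
\sum_{s\geq1}K_j^s\,2^{20s}(4K_j^{-0.2})^{10s}=\sum_{s\geq1}(2^{40}/K_j)^s<1.
\]
\end{IEEEproof}

Denote the columns of this matrix by $h_j(a)$, $a\in A_j$. The \emph{sketch} $\sigma(x)$ of a position is $1$ if $x\in S$ and $0$ otherwise. The sketch of a level-$j$ node $v$ with children $u_a$ is the integer vector
\begin{align}
\sigma(v)&=\sum_{a\in A_j}\sigma(u_a)\otimes h_j(a)\label{eqn:sketch1}\\
&=\sum_{x\in S\cap v}h_1(a_1)\otimes\cdots\otimes h_j(a_j),\label{eqn:sketch2}
\end{align}
where $(a_1,\ldots,a_j)$ is the address of $x$ in $v$. It has $M_j$ entries between $0$ and $N_j$, and it is nonzero exactly when $v$ is occupied. When level $j$ is under discussion, $\tO(\cdot)$ hides a fixed power of $\log K_j$.

\begin{lemma}\label{lem:read}
Let $v$ be a node of type $\kappa\in\{0,1\}^j$, $j\geq1$. A circuit of size $\cO(N_j^3)$ computes from $\sigma(v)$ one bit for each address in $v$, indicating whether that position is $\kappa$-exposed.
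\end{lemma}
\begin{IEEEproof}
By \eqref{eqn:sketch1}, $\sigma(v)$ has one block for each row of the matrix, equal to the sum of $\sigma(u_a)$ over the columns $a$ that meet the row. Let $W$ be the set of columns that meet only rows with nonzero blocks. Sketches are nonnegative, so $W$ contains the labels of all occupied children.

If $v$ is light, at most $20t_j$ blocks are nonzero, and Lemma~\ref{lem:matrix} gives $|W|<2t_j$. Hence $|W|\geq2t_j$ certifies that $v$ is heavy. Suppose instead that $|W|<2t_j$. By the same lemma, each nonempty subset of $W$ has a row that is met by exactly one of its columns. Such a row reveals the sketch of one child, which we subtract before repeating. After at most $K_j$ passes we know the sketches of all children, and hence whether $v$ is light. A pass uses $\tO(K_jM_{j-1})\leq\tO(N_j)$ gates.

We hand the recovered sketches to the children if $v$ is light, and zero vectors if it is heavy. Recursion down to level $0$ gives the required bits. There are $N_j/N_i$ descendants at level $i$, each using $\tO(K_iN_i)$ gates. The total is $\tO(N_j^2)=\cO(N_j^3)$.
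\end{IEEEproof}

\subsection{Linear-Size Compaction Based on Ramanujan Graphs}
During phase $j$, our circuit holds only the sketches of the level-$j$ nodes. Algorithm~\ref{algo:step} carries out one step of Algorithm~\ref{algo:peel} on this representation. All lists have a fixed number of entries, some of which may be blank.

\begin{algorithm}
\caption{The step of type $\kappa\in\{0,1\}^{j+1}$, performed on level-$j$ sketches.}
\label{algo:step}
\begin{algorithmic}[1]
\STATE \label{st:gather}Each node $u$ of type $\kappa$ counts its occupied children. If $u$ is light, it gathers their labels and sketches into $t_{j+1}$ entries. Otherwise, it leaves these entries blank.
\STATE \label{st:read}The node $u$ applies Lemma~\ref{lem:read} to each entry and converts addresses to names. This gives a list, with $t_{j+1}N_j$ entries, of its $\kappa$-exposed positions.
\STATE \label{st:send}Let $v=[\kappa';y']$ be any level-$(j+1)$ node such that $\kappa'$ and $\kappa$ end in the same symbol. For each nonzero quaternion $\beta$ of norm at most $N_j^2$, the node $v$ receives the list of $[\kappa;\beta^{-1}y']$. It keeps the names for which \eqref{eqn:beta} equals $\beta$.
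\STATE \label{st:update}For each name kept, $v$ computes the address $(a_1,\ldots,a_{j+1})$ in $v$ and subtracts $h_1(a_1)\otimes\cdots\otimes h_j(a_j)$ from the sketch of its child with label $a_{j+1}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:loose}
There is an absolute constant $\delta>0$ such that $\delta$-loose compactors of cost $\cO(n)$ exist for all $n$.
\end{theorem}
\begin{IEEEproof}
This is proved in Appendix~\ref{app:loose}.
\end{IEEEproof}

We can now state our main result.

\begin{theorem}\label{thm:main}
The following hold for all $n,k,w\geq1$, with absolute implied constants.
\begin{enumerate}
\item Compaction of $n$ records with $w$-bit payloads has Boolean circuits of size $\cO(nw)$ and depth $\cO(\log n+\log w)$.
\item For any $r$, the $r$ records with the smallest $k$-bit keys can be moved to the front by a circuit of size $\cO(n(k+w))$.
\item Sorting by $k$-bit keys has circuits of size $\cO(nk(k+w))$. If $n>2^{4k+7}$, the depth can simultaneously be made $\cO(\log n+\log w)$.
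\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Thm.~\ref{thm:loose}, Corollary~\ref{cor:sort} and Lemma~\ref{lem:depth} give the last two parts. The first part is the case $k=1$ of the third. For $n\leq2^{11}$, we use a fixed sorting network.
\end{IEEEproof}

\subsection{Discussion}
\subsubsection{Routing in Superconcentrators}
Apply the swap circuit of Lemma~\ref{lem:tight} to $2n$ positions, with the red records among the first $n$ and the blue records among the last $n$. Each selector carries a single record, so the red records reach the blue positions along vertex-disjoint paths. We thus obtain a superconcentrator with $\cO(n)$ edges whose routes are computed by $\cO(n)$ Boolean gates. Unrolling the routing procedure of~\cite{Pippenger} takes $\cO(n\log n)$ gates.

\subsubsection{Gap Between Achievable Size and Lower Bounds}
For compaction with $n\geq2$, only constant factors remain. The $nw$ output payload bits are distinct functions and none is an input, so $\Omega(nw)$ gates are needed. An output depends on $n$ inputs and a key influences $w$ outputs, so the depth is $\Omega(\log n+\log w)$. For sorting with $k\leq\log n$, a circuit that moves payloads as indivisible units needs $\Omega(nk)$ selectors~\cite{LSX}, and Corollary~\ref{cor:sort} now meets this bound. We do not claim that the size $\cO(nk(k+w))$ is optimal among unrestricted circuits when $k$ grows.

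\subsubsection{Uniformity}
Appendix~\ref{app:depth} uses the new construction only in a subcircuit of size $(\log\log n)^{\cO(1)}$, which can be found by exhaustive search in time $n^{o(1)}$. The logarithmic-depth circuits of Thm.~\ref{thm:main} can therefore be assembled from those of~\cite{LS} in deterministic polynomial time.

\section{Conclusion and Future Directions}
We have shown that compaction can be performed in linear size and logarithmic depth for every payload length, and that the iterated logarithms in the known bounds for sorting short keys are unnecessary. The proof peels erasures on a tower of split nodes whose adjacent levels are joined by Ramanujan graphs.

Our constants are far too large for practical use, and we have not tried to reduce them. A tower with the property in Lemma~\ref{lem:local} and slowly growing degrees would be a first step in that direction. It would also be interesting to know whether the $\cO(nk^2)$ control gates in Corollary~\ref{cor:sort} can be reduced to $\cO(nk)$, matching the number of selectors.

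\appendices
\section{Proof of Lemma~\ref{lem:depth}}\label{app:depth}
If $n$ is bounded or $k+w\geq\log\log\log n$, then Thm.~\ref{thm:LS} already gives the claim. Assume otherwise. Add a leading key bit, to be set only in dummy records, and continue to write $k$ for the key length. Put
\[
b=\lceil\log\log n\rceil,\qquad B=2^{k+1}b^2\leq2b^3,
\]
and pad $n$ to a multiple of $B$. Every application of Thm.~\ref{thm:LS} below is to $n/b$ items with keys of at most $k+1$ bits, so its hypothesis holds for large $n$.

First, sort each block of $B$ consecutive records with the assumed circuit. The total size is $\cO(nk(k+w))$. The depth is at most the size of one block circuit, which is $\cO(Bk(k+w))=o(\log n)$.

Cut each block into \emph{chunks} of $b$ consecutive records. A chunk is \emph{pure} if all its keys are equal. It is \emph{ordinary} if it is pure and the preceding chunk in its block is pure with the same key. All other chunks are \emph{special}. These properties can be tested in size $\cO(nk)$ and depth $\cO(bk)$. A block has fewer than $2^k$ impure chunks and at most $2^k$ special pure chunks. Hence there are at most $n/b^2$ special chunks in all.

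Regard each chunk as a single payload of $b(k+w)$ bits. For such payloads, the last factor in Thm.~\ref{thm:LS} is bounded. Use that theorem to move the special chunks to the front. Call the first $n/b^2$ chunks the \emph{head}; every chunk outside the head is ordinary. Sort the $n/b$ individual records in the head by Thm.~\ref{thm:LS}, keeping the chunk boundaries in place. This takes size $\cO(nk(k+w))$, since $(\log^* n)^{\cO(1)}=\cO(b)$.

Each chunk $C$ is now sorted internally. Let $f(C)$ and $l(C)$ be its first and last keys. We claim that any two distinct chunks satisfy
\begin{equation}\label{eqn:comparable}
l(C)\leq f(C')\quad\text{or}\quad l(C')\leq f(C).
\end{equation}
This is clear if both are in the head, and also if both are outside it, since they are then pure. Let $C$ be outside the head with key $a$, and let $C'$ be in the head. The first pure chunk with key $a$ in the original block of $C$ was special, so the head contains at least $b$ records with key $a$. If $f(C')<a<l(C')$, then $C'$ would contain all of these and two more records. This is impossible, which proves \eqref{eqn:comparable}.

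Finally, use Thm.~\ref{thm:LS} to sort the chunks by the $(k+1)$-bit key $f(C)+l(C)$. Suppose that $C$ then precedes $C'$. If the second alternative in \eqref{eqn:comparable} holds, the four keys involved must be equal. Thus $l(C)\leq f(C')$ in either case, and the array is sorted. Each stage has size $\cO(nk(k+w))$ and depth $\cO(\log n)$. \hfill\IEEEQED

\section{Proof of Thm.~\ref{thm:loose}}\label{app:loose}
\subsection{Choice of the Primes}
For $z\geq7$, let $P(z)$ be the least prime congruent to $1$ modulo $4$ that is at least $z$. We have $P(z)\leq2z$~\cite{Breusch}, so $z\leq P(z)+1\leq3z$. Define
\[
K_1^*=P(2^{100})+1,\qquad K_{j+1}^*=P\big((K_j^*)^{200}\big)+1,
\]
and let $N_j^*=K_1^*\cdots K_j^*$ and $\delta=1/N_3^*$. If $n<N_3^*$, no record is marked and there is nothing to do.

Otherwise, choose $J\geq3$ with $N_J^*\leq n<N_{J+1}^*$. Put $K_j=K_j^*$ for $j<J$, and $K_J=P(n/N_{J-1}^*)+1$. Then $n\leq N_J\leq3n$ and
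\[
K_{J-1}^{200}\leq K_J\leq3K_J^*K_{J+1}^*\leq3^{203}K_{J-1}^{40200},
\]
so \eqref{eqn:growth} holds. Build the tower of Algorithm~\ref{algo:tower} and pad the input with unmarked records. The marked set satisfies $|S|\leq\delta n\leq N_J/N_2$, so Lemmas~\ref{lem:decay} and~\ref{lem:load} apply. The numbers $K_1$ and $t_1$ are absolute constants.

By \eqref{eqn:growth} and \eqref{eqn:small}, the quantities $2^j$, $\log K_{j+1}$ and $\log K_{j+2}$ are all $\cO(\log K_j)$. They are absorbed by $\tO(\cdot)$ at level $j$, and so is the number of steps in phase $j$.

\subsection{Operations on Lists}
Consider a list of $\ell$ entries of $b$ bits each. With Batcher's network~\cite{Batcher} and sequential scans, each of the following takes $\ell b(\log2\ell)^{\cO(1)}$ gates.
\begin{itemize}
\item \emph{Gathering:} move the nonblank entries to the front. This is one sort.
\item \emph{Numbering:} given a destination for each entry, number the entries with a common destination consecutively. This is a sort and a scan.
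\item \emph{Delivering:} given at most $\ell$ possible destinations, output for each of them the sum of the integer vectors addressed to it. Append a zero entry for each destination, and sort by destination with the appended entry last in its group. Accumulate each sum in that entry by a scan. Then sort the appended entries to the front, in order of destination.
\end{itemize}
We apply these operations only within single nodes, so their overhead is polylogarithmic in the size of the node.

\subsection{Correctness of a Step}
Suppose that the stored level-$j$ sketches are those of the current set $S$. By Lemma~\ref{lem:read}, Steps~\ref{st:gather} and~\ref{st:read} of Algorithm~\ref{algo:step} list exactly the $\kappa$-exposed positions, each once.

Every $\beta$ in Step~\ref{st:send} has norm less than $p_{j+2}$ and thus permutes $X_{j+1}$. The sender $[\kappa;\beta^{-1}y']$ is therefore well defined. It does not depend on $S$, so the lists travel on fixed wires. The value \eqref{eqn:beta} depends only on the name of $x$, and this name is the same in all level-$(j+1)$ nodes containing $x$. By Lemma~\ref{lem:local}, a name is kept by $v$ only if its position lies in $v$. Conversely, a $\kappa$-exposed position $x\in v$ is kept exactly once, from the list indexed by $\beta(x)$.

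Each level-$j$ node has exactly one parent whose type ends in the last symbol of $\kappa$. By \eqref{eqn:sketch2}, Step~\ref{st:update} subtracts from its sketch precisely the contributions of the removed positions. The stored sketches are thus those of the new set $S$.

\subsection{Cost of Peeling}
The initial level-$1$ sketches take $\cO(N_J)$ gates. Fix a phase $j$, and write $K=K_{j+1}$, $t=t_{j+1}$, $N=N_j$ and $M=M_j$. We count the gates used by one level-$(j+1)$ node in one step.

Step~\ref{st:gather} gathers from $K$ sketches and takes $\tO(KM)$ gates. Step~\ref{st:read} takes $\tO(tN^3)$ gates. In Step~\ref{st:send}, a node receives at most $(2N+1)^4tN=\cO(tN^5)$ entries. Evaluating \eqref{eqn:beta} and the address takes $\tO(1)$ gates per entry. The tensor product in Step~\ref{st:update} is read from a table of $N$ rows of $M$ bits, with $\tO(N^2)$ gates per entry. By \eqref{eqn:small},
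\[
tN^7\leq2K^{0.67}\leq K,
\]
so Step~\ref{st:read} and all this work on entries take $\tO(K)$ gates. Delivering the vectors to the $K$ children and subtracting them takes $\tO(KM)$ gates. At the end of the phase, the node computes its own sketch from \eqref{eqn:sketch1}. This also takes $\tO(KM)$ gates, because each column $h_{j+1}(a)$ has only $20$ ones.

There are $2^{j+1}N_J/(NK)$ nodes at level $j+1$. By \eqref{eqn:shrink}, the whole of phase $j$ takes
\begin{equation}\label{eqn:phasecost}
\tO(N_JM/N)=\tO(N_JK_j^{-0.2})
\end{equation}
gates.

\subsection{Cost of Collecting the Assignment}
We compute the list of names of $D(v)$ for all nodes $v$, going down from level $J-1$ to level $1$. By Lemma~\ref{lem:load}, $T_i=t_iN_{i-1}$ entries suffice at level $i$.

Let $v$ have level $i$ and type $\kappa$. Then $D(v)$ is the disjoint union of the positions of $v$ removed in steps of type $\kappa$ and the sets $D(v')\cap v$, where $v'$ ranges over the parents of $v$. The first part is empty if $i=1$. Otherwise, $v$ has already listed it in Step~\ref{st:read}, in $\cO(\log K_i)$ lists of $T_i$ entries. The second part is absent if $i=J-1$.

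A parent $v'$ holds $T_{i+1}\leq K_{i+1}$ entries. For each name it computes the label of the child containing that position, and it drops the last coordinate to obtain the name in that child. It then numbers the entries for each child. No child $v$ gets more than $T_i$ names, because $D(v')\cap v\subseteq D(v)$. The parent can therefore deliver the names to $K_{i+1}T_i$ destinations, indexed by a child and a number, with $\tO(K_{i+1}T_i)$ gates. Each child gathers its own lists and the two it receives into $T_i$ entries, with $\tO(T_i)$ gates. In total, level $i$ takes
\begin{equation}\label{eqn:listcost}
\tO(N_JT_i/N_i)=\tO(N_JK_i^{-0.4})
\end{equation}
gates.

Adding \eqref{eqn:phasecost} and \eqref{eqn:listcost} over all levels, we find that the number of gates is
\[
\cO(N_J)\Big(1+\sum_{j=1}^{J-1}K_j^{-0.2}(\log K_j)^c\Big)
\]
for an absolute constant $c$. Each term of the sum is $\cO(K_j^{-0.1})$, and $K_j\geq2^j$. The total is therefore $\cO(N_J)=\cO(n)$.

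\subsection{Moving the Records}
So far the circuit has read only the marks. Give each level-$1$ node $v$ one slot for each of the $t_1$ entries in its list. A slot is filled if its entry is nonblank, and it then selects the named record among the $K_1$ positions of $v$. By Lemma~\ref{lem:load}, every marked record enters exactly one slot. The number of slots is
\[
2t_1N_J/K_1\leq12K_1^{-0.4}n\leq\lfloor n/2\rfloor.
\]
On the return path, each position selects among its own record and the $2t_1$ slots of its two parents, taking the slot that names it if there is one. Since $K_1$ is an absolute constant, both directions need $\cO(n)$ selectors and control gates. \hfill\IEEEQED

\end{document}
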